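\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\TS}{\mathcal T}
\newcommand{\sing}{\Sigma^{\mathrm{sing}}}
\newcommand{\reg}{\Sigma^{\mathrm{reg}}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title{Joint genericity of Laplacian eigenpairs on metric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alon proved that a polynomial condition on one eigenpair of a compact metric graph either holds identically or fails for generic edge lengths. We extend this dichotomy to any finite number of eigenpairs, and we let the condition involve the eigenvalues and the lengths themselves. It follows that the non-zero eigenvalues are generically algebraically independent, once loop states and three exceptional graphs are set aside. This answers a question of Sarnak. We also compute the dimension of the set of lengths with a multiple eigenvalue, proving a conjecture of Colin de Verdi\`ere on the singular set of the secular manifold. Finally, for every graph and every choice of lengths, a positive proportion of the eigenfunctions vanish at no vertex. These results settle the three conjectures with which Alon's paper ends.
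\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a finite connected graph with $N$ edges. A vector of lengths $\ell\in\R_+^N$ turns it into a metric graph $(\Gamma,\ell)$. We consider the operator $\Delta=-d^2/dt^2$ with standard vertex conditions, and write $\spec(\Gamma,\ell)$ for the non-negative square roots of its eigenvalues. We ask which relations among eigenvalues and eigenfunctions survive a change of $\ell$.

Friedlander \cite{Fr} proved that the spectrum is generically simple unless $\Gamma$ is a circle. Berkolaiko and Liu \cite{BL} added that, generically, only eigenfunctions supported on a loop vanish at a vertex. Alon \cite{Al} placed both results in one framework. His main theorem says that a homogeneous polynomial in the vertex data of an eigenfunction either vanishes on all eigenfunctions of simple eigenvalues with a given symmetry, or generically on none of them. That theorem treats one eigenpair at a time, and the proof gives codimension one for the exceptional lengths. We improve it in both respects.

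\smallskip\noindent\emph{Several eigenpairs.}
Kurasov and Sarnak \cite{KS,Ku} showed that for $\Q$-independent lengths the spectrum spans an infinite-dimensional space over $\Q$, with three exceptional graphs. Assuming Schanuel's conjecture, they obtained infinite transcendence degree when the lengths are also algebraic. Sarnak asked whether the whole spectrum is linearly independent over $\Q$ for generic $\ell$. Alon \cite[\S7.1]{Al} conjectured that it is, and proposed extending his theorem to products of trace spaces. (For Riemannian metrics, where there are infinitely many parameters, see \cite{FHL}.) Theorem \ref{thm:joint} gives such an extension, even for eigenpairs of different graphs. Corollary \ref{cor:indep} deduces algebraic independence of the eigenvalues, unconditionally.

\smallskip\noindent\emph{The size of the exceptional set.}
Multiple eigenvalues correspond to singular points of a hypersurface $\Sigma(\Gamma)\subset\T^N$, the secular manifold. Colin de Verdi\`ere \cite[\S1]{CdV} asked whether, for irreducible $\Sigma(\Gamma)$, they have codimension at least two in it, as the von Neumann--Wigner rule predicts. This is recorded as a conjecture in \cite{BL} and \cite[\S7.3]{Al}. Chamberlain \cite{Ch} proved it for trees, and we know of no earlier proof beyond that case. Theorem \ref{thm:sing} proves it in general and gives the exact dimension.

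\smallskip\noindent\emph{Arbitrary lengths.}
Hofmann, Kennedy, Mugnolo and Pl\"umer \cite{HKMP} conjectured that every eigenbasis of every metric graph contains infinitely many fully supported functions; see \cite[\S7.2]{Al}. This was known for commensurable lengths \cite{HKMP}, for $\Q$-independent lengths \cite{ABB}, and for trees and graphs with a Dirichlet vertex \cite{PT,Ku2}. Theorem \ref{thm:support} proves it with positive density.

\smallskip
The proof of Theorem \ref{thm:joint} has two steps. We first eliminate the eigenfunctions with Alon's adjugate matrix. We then regard the eigenvalues as functions of $\ell$ and apply Ax's theorem, the functional form of Schanuel's conjecture. The work lies in verifying its linear independence hypothesis. For Theorem \ref{thm:sing}, we show that too large a singular set would carry two eigenfunctions that are orthogonal on each edge, and we count the parameters of such pairs.

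Section 2 fixes notation and Section 3 states the results. Sections 4 and 5 study dilations and singular points of the secular manifold. Section 6 proves the theorems, and Section 7 describes what remains open.

\section{Preliminaries and notation}
\subsection{Metric graphs and the trace space}
Loops and multiple edges are allowed, and edges are labelled by $1,\dots,N$. The standard conditions at a vertex $v$ require that $f$ is continuous and that the outgoing derivatives $\partial_ef(v)$ sum to zero. We write $\beta$ for the first Betti number. A \emph{flower} has one vertex. A \emph{mandarin} has two vertices, joined by every edge. A \emph{star} has one vertex joined to $N$ leaves. The \emph{figure-eight} is the flower with two edges.

\begin{ass}\label{ass}
The graph $\Gamma$ is finite and connected, has no vertex of degree two, and is neither an interval nor a figure-eight.
\end{ass}

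Vertices of degree two can be suppressed, so this only removes the interval, the circle and the figure-eight. Their spectra are finite unions of arithmetic progressions. The assumption is in force everywhere except in Theorem \ref{thm:support}. It implies $N\ge2$, and $N\ge3$ for flowers, stars and graphs without loops.

Let $S$ be the $2N\times2N$ bond scattering matrix. If a directed edge $b$ ends at the vertex $v$ where $b'$ starts, then $S_{b'b}=2/\deg v$, except that $S_{b'b}=r_v:=2/\deg v-1\neq0$ when $b'$ is the reversal of $b$. All other entries vanish. Put
\[
U(z)=\operatorname{diag}(z,z)S,\qquad P_\Gamma(z)=\det(I-U(z)),\qquad \Sigma(\Gamma)=\{z\in\T^N:P_\Gamma(z)=0\}.
\]
Let $\sing(\Gamma)$ be the part of $\Sigma(\Gamma)$ where $\nabla P_\Gamma=0$, and let $\reg(\Gamma)$ be the rest. For an eigenpair $(k^2,f)$ with $k>0$, the \emph{trace} $\tr_k(f)\in\C^{4N}$ lists $f(v)$ and $k^{-1}\partial_ef(v)$ at all ends of edges. The \emph{trace space} $\TS(\Gamma)$ is the set of all pairs $(\exp(ik\ell),\tr_k(f))$, where $\exp(ik\ell)=(e^{ik\ell_e})_e$.

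We use the following facts from \cite[\S\S4--6]{Al}. There is a constant injective matrix $M$ such that the traces of the $k^2$-eigenspace form the space $M\ker(I-U(z))$, where $z=\exp(ik\ell)$. The eigenvalue is simple exactly when $z\in\reg(\Gamma)$. Also $\dim\Sigma(\Gamma)=N-1$ and $\dim\sing(\Gamma)\le N-2$.

Following \cite{Al}, a subset of $\R_+^N$ is \emph{strongly generic} if its complement is a countable union of closed subanalytic sets of positive codimension. Such sets are residual, have full measure, and are stable under countable intersections. The lengths with simple spectrum form a strongly generic set \cite[\S6]{Al}.

\subsection{Types of eigenpairs}
For $N\ge3$ define
\begin{equation}\label{eq:ppm}
p_+(z)=-\frac1N\sum_e(z_e-1)\prod_{e'\ne e}(z_{e'}+1),\qquad p_-(z)=p_+(-z).
\end{equation}
The coefficient of each $z_e$ in $p_\pm$ is $\pm(N-2)/N$.

\begin{thm}[Kurasov--Sarnak \cite{KS,Ku}; see {\cite[\S5]{Al}}]
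If $\Gamma$ is a mandarin, then $P_\Gamma=p_+p_-$ and both factors are irreducible. Otherwise $P_\Gamma=p_\Gamma\prod_{e\ \mathrm{loop}}(1-z_e)$ with $p_\Gamma$ irreducible. The degree of $p_\Gamma$ in $z_e$ is one if $e$ is a loop and two if it is not. For a flower, $p_\Gamma=p_+$.
\end{thm}

We write $Z(p)$ for the zero set of $p$ in $(\C^*)^N$.

\begin{defn}
A \emph{type} is a pair $(\Gamma,p)$, where $p=p_\pm$ if $\Gamma$ is a mandarin and $p=p_\Gamma$ otherwise. An eigenpair $(k^2,f)$ of $(\Gamma,\ell)$ is \emph{of type} $(\Gamma,p)$ if $k>0$, the eigenvalue is simple, and $p(\exp(ik\ell))=0$. We put
\[
\TS(\Gamma,p)=\{(z,x)\in\TS(\Gamma):z\in\reg(\Gamma)\cap Z(p),\ x\ne0\}.
\]
\end{defn}

The factor $1-z_e$ accounts for the \emph{loop states}, which are supported on the loop $e$ and have $k\in(2\pi/\ell_e)\mathbb N$. Every other eigenpair with a simple non-zero eigenvalue has exactly one type. We write $\spec^\circ(\Gamma,\ell)$ for the set of these $k$.

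\subsection{Three further results}
\begin{thm}[Berkolaiko--Liu \cite{BL}]\label{thm:BL}
For a residual set of $\ell$, every eigenfunction of $(\Gamma,\ell)$ that vanishes at a vertex is supported on a single loop.
\end{thm}

\begin{thm}[\cite{BG,BW,CdV}]\label{thm:BG}
Let $\ell$ be $\Q$-independent. As $T\to\infty$, the measures $T^{-1}\sum\delta_{\exp(ik\ell)}$, summed over $k\in\spec(\Gamma,\ell)\cap(0,T]$, converge weakly to a finite measure on $\Sigma(\Gamma)$. The limit is absolutely continuous with respect to $(N-1)$-dimensional volume.
\end{thm}

\begin{thm}[Ax {\cite[Theorem 3]{Ax}}]\label{thm:Ax}
Let $y_1,\dots,y_s$ be holomorphic on a connected open subset of $\C^N$ and linearly independent over $\Q$ modulo constants. Then
\[
\trdeg_\C\C(y_1,\dots,y_s,e^{y_1},\dots,e^{y_s})\ge s+\operatorname{rank}(\partial y_j/\partial\ell_e).
\]
\end{thm}

\section{Main results}
There is one coincidence to avoid. The secular equation of the star is $\sum\tan(k\ell_e)=0$, while that of $p_+$ is $\sum\tan(k\ell_e/2)=0$. Their solutions differ by a factor of two. We call a list of types \emph{admissible} if all its graphs have $N$ edges and it does not contain both the star and a type with $p=p_+$. Repetitions are allowed. In particular, any list of types of a single graph is admissible.

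\begin{thm}[Joint trace space genericity]\label{thm:joint}
Let $(\Gamma_j,p_j)$, $1\le j\le n$, be an admissible list. Let $q$ be a polynomial in $\ell\in\C^N$ and in $(k_j,z_j,x_j)\in\C\times\C^N\times\C^{4N}$, $1\le j\le n$, that is homogeneous in each $x_j$. Suppose that $q$ does not vanish identically on
\begin{equation}\label{eq:product}
\C^N\times\prod_{j=1}^n\big(\C\times\TS(\Gamma_j,p_j)\big).
\end{equation}
\begin{enumerate}
\item For a strongly generic set of $\ell$, every $(\Gamma_j,\ell)$ has simple spectrum, and
\begin{equation}\label{eq:nonzero}
q\Big(\ell;\big(k_j,\exp(ik_j\ell),\tr_{k_j}(f_j)\big)_{j=1}^n\Big)\ne0
\end{equation}
for all eigenpairs $(k_j^2,f_j)$ of type $(\Gamma_j,p_j)$ with $k_1,\dots,k_n$ distinct.
\item Let $\ell$ be any $\Q$-independent vector such that $q(\ell;\cdot)$ does not vanish identically on $\prod_j(\C\times\TS(\Gamma_j,p_j))$. Then only $o(T^n)$ tuples $(k_j)\in(0,T]^n$ of these types violate \eqref{eq:nonzero}.
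\end{enumerate}
\end{thm}

The coordinates $\ell$, $k_j$ and $z_j$ in \eqref{eq:product} are unrelated to one another. Thus, generically, the only polynomial relations among different eigenpairs are consequences of the identities defining each trace space. The trace space genericity theorems of \cite{Al} are the case where $n=1$ and $q$ does not involve $\ell$ or $k_1$.

\begin{cor}[Independent spectrum]\label{cor:indep}
Let $K\subset\C$ be a countable field. There is a strongly generic set of $\ell\in\R_+^N$ for which every graph with $N$ edges satisfying Assumption \ref{ass} has simple spectrum, and the following hold.
\begin{enumerate}
\item For each $\Gamma$, the lengths $\ell_1,\dots,\ell_N$ and the elements of $\spec^\circ(\Gamma,\ell)$ are together algebraically independent over $K$.
\item The same is true for the set $\bigcup_\Gamma\spec^\circ(\Gamma,\ell)$, where $\Gamma$ runs over all these graphs except the star.
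\item For each $\Gamma$, the elements of $\spec^\circ(\Gamma,\ell)$ and the numbers $2\pi/\ell_e$, $e$ a loop, are together linearly independent over $\Q$. If $\Gamma$ has no loops, the whole non-zero spectrum is linearly independent over $\Q$.
\end{enumerate}
\end{cor}

Let $\mathcal M(\Gamma)$ be the set of $\ell\in\R_+^N$ for which $(\Gamma,\ell)$ has a multiple eigenvalue.

\begin{thm}[The singular set]\label{thm:sing}
We have
\[
\dim\sing(\Gamma)=\begin{cases}N-2&\text{if $\Gamma$ has a loop or is a mandarin with $N\ge4$,}\\ N-3&\text{otherwise.}\end{cases}
\]
The Hausdorff dimension of $\mathcal M(\Gamma)$ is $\dim\sing(\Gamma)+1$. In the second case, any two length vectors with simple spectrum are joined by two straight segments along which the spectrum stays simple.
\end{thm}

The second case includes every graph with irreducible $P_\Gamma$, so this proves Colin de Verdi\`ere's conjecture.

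\begin{thm}[Non-vanishing for all lengths]\label{thm:support}
Let $(\Gamma,\ell)$ be any compact connected metric graph, and let $(f_n)$ be any orthonormal eigenbasis, ordered by eigenvalue. The set of $n$ for which $f_n$ vanishes at no vertex has positive lower density. These eigenfunctions have full support.
\end{thm}

\section{Dilations of the secular manifold}
We regard $(\C^*)^N$ as a group and write $[a]z=(z_1^a,\dots,z_N^a)$ for a non-zero integer $a$. This map is finite and unramified, and its kernel is denoted by $\mu_a^N$. For a type $(\Gamma,p)$ let
\[
G(p)=\{\zeta\in(\C^*)^N:\zeta Z(p)=Z(p)\}.
\]
Since $p$ is irreducible and $p(0)=1$, these are the $\zeta$ with $p(\zeta z)=p(z)$.

\begin{lem}\label{lem:stab}
If $\Gamma$ is a flower or a mandarin, then $G(p)$ is trivial. Otherwise $G(p)\subset\{\pm1\}^N$ and $|G(p)|\le2^{N-\beta}$. In all cases, $[a]Z(p)$ is preserved by only finitely many translations.
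\end{lem}

\begin{proof}
The first claim follows from the linear terms of \eqref{eq:ppm}. In the remaining cases, $\zeta\in G(p)$ satisfies $\zeta^\alpha=1$ for every monomial $z^\alpha$ in the Taylor series of
\[
-\log p=\sum_{j\ge1}\frac1j\operatorname{Trace}U(z)^j+\sum_{e\ \mathrm{loop}}\log(1-z_e).
\]
The traces are sums over closed walks. The following monomials have non-zero coefficients.
\begin{itemize}
\item For a non-loop edge $e=uv$, the coefficient of $z_e^2$ is $r_ur_v$.
\item For a loop $e$ at $v$ and a non-loop edge $e'=uv$, the coefficient of $z_ez_{e'}^2$ is $2(2/\deg v)^2r_u$.
\item For a simple cycle $c$ with at least two edges, the coefficient of $\prod_{e\in c}z_e$ is $2\prod_{v\in c}(2/\deg v)$.
\end{itemize}
Every loop meets a non-loop edge, as $\Gamma$ is not a flower. Hence $\zeta\in\{\pm1\}^N$, and the product of the $\zeta_e$ over any cycle is $1$. These are $\beta$ independent conditions.

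Finally, suppose that $[a]\eta$ preserves $[a]Z(p)$. Then $\eta Z(p)=\omega Z(p)$ for some $\omega\in\mu_a^N$, by irreducibility. So $\eta$ lies in the finite group $\mu_a^NG(p)$.
\end{proof}

\begin{lem}[No common dilation]\label{lem:dil}
Let $(\Gamma_1,p_1),(\Gamma_2,p_2)$ be an admissible list. If $[a]Z(p_1)=[b]Z(p_2)$ for coprime positive integers $a,b$, then $a=b=1$.
\end{lem}

\begin{proof}
Let $h$ be an irreducible polynomial defining the common image. Put $G_1=G(p_1)\cap\mu_a^N$ and $G_2=G(p_2)\cap\mu_b^N$. As $[a]$ is unramified,
\begin{equation}\label{eq:norm}
h([a]z)=\mathrm{const}\cdot\prod_{\zeta\in\mu_a^N/G_1}p_1(\zeta z),
\end{equation}
and similarly for $b$. Let $d_j(e)\in\{1,2\}$ be the degree of $p_j$ in $z_e$. Comparing degrees gives
\begin{equation}\label{eq:degrees}
a^{N-1}d_1(e)/|G_1|=b^{N-1}d_2(e)/|G_2|\qquad\text{for every }e.
\end{equation}
By Lemma \ref{lem:stab}, the $|G_j|$ are powers of two. So $a$ and $b$ have the same odd part, and we may assume that $b=1$, $a=2^m$ and $h=p_2$. Suppose that $m\ge1$.

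If $\Gamma_1$ is a flower or a mandarin, then \eqref{eq:degrees} reads $2^{m(N-1)}=d_2(e)$, which is impossible for $N\ge3$. Otherwise, \eqref{eq:degrees} for a non-loop edge gives $m(N-1)\le N-\beta$, where $\beta=\beta(\Gamma_1)$. Thus $\beta\le1$. Also $m=1$, because a tree has $N\ge3$.

Since $\sum_v(\deg v-2)=2\beta-2\le0$, the graph $\Gamma_1$ has a pendant edge $e$. It is attached at a vertex of degree $d\ge3$. When all other variables are set to zero, $p_1$ becomes $1+\gamma z_e^2$ with $\gamma=(d-2)/d$. By \eqref{eq:norm}, the same restriction of $p_2$ is $(1+\gamma z_e)^\nu$ with $\nu=2^N/|G_1|$.

If $d_2(e)=2$, this restriction of $p_2$ would have the form $1-r_ur_vz_e^2$, with no linear term. Hence $d_2(e)=1$ and $\nu=1$. It follows that $p_1(z)=p_2([2]z)$. So $p_2$ has degree one in every variable, which means that $p_2=p_\pm$. Comparing linear terms gives $(d-2)/d=\pm(N-2)/N$. Therefore $p_2=p_+$ and $d=N$. Moreover $|G_1|=2^N$ forces $\beta=0$, so $\Gamma_1$ is the star. This contradicts admissibility.
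\end{proof}

\section{The singular set of the secular manifold}
For $\theta\in\R_+^N$, let $E(\theta)$ be the real eigenspace of $(\Gamma,\theta)$ for the eigenvalue $1$. Its traces depend only on $\exp(i\theta)$, and we use $\theta$ as a local coordinate on $\T^N$. Thus $\sing(\Gamma)$ is the set where $\dim E(\theta)\ge2$. For $f,g\in E(\theta)$, the function
\[
m_e(f,g)=fg+f'g'
\]
is constant along the edge $e$. Clearly $m_e(f,f)=0$ exactly when $f$ vanishes on $e$. Write $f_v=f(v)$. If $e=uv$, then
\begin{align}
\sin\theta_e\cdot\partial_ef(v)&=f_u-f_v\cos\theta_e,\label{eq:dtn}\\
\sin^2\theta_e\cdot m_e(f,g)&=f_ug_u+f_vg_v-(f_ug_v+f_vg_u)\cos\theta_e.\label{eq:me}
\end{align}

\subsection{First variation and supports}
The next lemma is the multiple-eigenvalue version of the description of the normal to $\reg(\Gamma)$ in \cite{CdV}.

\begin{lem}\label{lem:var}
Let $\theta^0\in\R_+^N$.
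\begin{enumerate}
\item If $\dim E$ is constant on a submanifold $X\ni\theta^0$, then $\sum_e\xi_em_e=0$ on $E(\theta^0)$ for every $\xi\in T_{\theta^0}X$.
\item If $\dim E(\theta^0)=2$ and the $m_e$ span all quadratic forms on $E(\theta^0)$, then $\sing(\Gamma)$ is a submanifold of dimension $N-3$ near $\theta^0$.
\end{enumerate}
\end{lem}

\begin{proof}
Divide every edge into the same number of equal pieces, each shorter than $\pi$. Values at the vertices and division points determine a function $f$ that solves $f''+f=0$ on each piece. The integral $\int(f'^2-f^2)$ is a quadratic form $D(\theta)$ in these values. It is analytic in $\theta$ and has kernel $E(\theta)$.

A piece of length $y$ with end values $A,B$ contributes $((A^2+B^2)\cos y-2AB)/\sin y$. The $y$-derivative of this is $-(A^2+B^2-2AB\cos y)/\sin^2y$. By \eqref{eq:me}, we get $\partial D/\partial\theta_e=-m_e$ on $E(\theta^0)$.

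Let $\Phi(\theta)$ be the Schur complement of $D(\theta)$ on $E(\theta^0)$. Near $\theta^0$ it is an analytic quadratic form of nullity $\dim E(\theta)$. At $\theta^0$ we have $\Phi=0$ and $d\Phi=-\sum m_e\,d\theta_e$. In case (1), $\Phi$ vanishes on $X$. In case (2), $\Phi$ is a submersion to a three-dimensional space, and its zero set is $\sing(\Gamma)$.
\end{proof}

\begin{lem}\label{lem:cone}
Let $Y\subset\T^N$ be semialgebraic of dimension $d<N$. The set of $\ell\in\R_+^N$ with $\exp(ik\ell)\in Y$ for some $k>0$ has Hausdorff dimension $d+1$ and contains a submanifold of that dimension.
\end{lem}

\begin{proof}
This set is the image of $\{(t,\theta)\in\R_+\times\R_+^N:\exp(i\theta)\in Y\}$ under $(t,\theta)\mapsto t\theta$, which gives the upper bound. Take a smooth point of $Y$ of dimension $d$. All its lifts to $\R_+^N$ have the same tangent space, so some lift $\theta$ does not belong to that space. The map is an immersion at $(1,\theta)$.
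\end{proof}

\begin{lem}\label{lem:inj}
Suppose that $\Gamma$ has no loops and $\dim\sing(\Gamma)\ge N-2$. Then $\sing(\Gamma)$ contains an analytic submanifold $X$ of dimension $N-2$ such that, for $\theta\in X$, no non-zero element of $E(\theta)$ vanishes on an edge.
\end{lem}

\begin{proof}
By the support of $f$ we mean the set of edges on which $f\not\equiv0$. Partition $\sing(\Gamma)$ according to $\dim E(\theta)$ and the collection of supports occurring in $E(\theta)$. This is a finite semialgebraic partition, so one part contains an analytic submanifold $X$ of dimension $N-2$.

Suppose that a proper non-empty set of edges occurs as a support on $X$, and let $H$ be a minimal one. The existence of an eigenfunction with support $H$ depends only on $(\theta_e)_{e\in H}$. It therefore defines a semialgebraic set $Y_H\subset\T^H$. Such an eigenfunction vanishes at a vertex. If $\dim Y_H\ge|H|-1$, then Lemma \ref{lem:cone}, applied to a hypersurface in $Y_H\times\T^{N-|H|}$, would give an open set of lengths contradicting Theorem \ref{thm:BL}. So $\dim Y_H\le|H|-2$.

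The projection $X\to\T^H$ takes values in $Y_H$, so the kernel of its differential has dimension at least $N-|H|$. Hence $\partial/\partial\theta_e$ is tangent to $X$ for every $e\notin H$. By Lemma \ref{lem:var}, $m_e=0$ for these edges. That is, all of $E(\theta)$ vanishes outside $H$.

Some edge $e\in H$ shares a vertex $v$ with an edge outside $H$, and all of $E(\theta)$ vanishes at $v$. Since $\dim E(\theta)\ge2$, some non-zero element also has $\partial_ef(v)=0$. Its support lies in $H\setminus\{e\}$, contradicting minimality.
\end{proof}

\subsection{Counting parameters}
\begin{prop}\label{prop:count}
If $\Gamma$ has no loops and $\dim\sing(\Gamma)\ge N-2$, then $\Gamma$ is a mandarin with $N\ge4$.
\end{prop}

\begin{proof}
Suppose that $\Gamma$ is not such a mandarin, and take $X$ from Lemma \ref{lem:inj}. For $\theta\in X$ we have $\dim E(\theta)=2$, and restriction to any edge is an isomorphism onto the solutions of $f''+f=0$. In particular every $m_e$ is positive definite, and $\Gamma$ has no leaves.

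\smallskip\noindent\textbf{Step 1: an orthogonal pair.}
By Lemma \ref{lem:var}, the forms $m_e$ span a space of dimension at most two. Shrink $X$ so that this dimension is constant. Locally on $X$ there is then a basis $f,g$ of $E(\theta)$, analytic in $\theta$, with
\begin{equation}\label{eq:orth}
m_e(f,g)=0\qquad\text{for every }e.
\end{equation}
Indeed, if the span is a line, take an orthonormal basis for $m_1$. Otherwise diagonalize a second form with respect to $m_1$; its two eigenvalues are distinct.

We allow $f$ and $g$ to be multiplied by independent positive constants. The phases $\theta_e$ and the vertex values $F_v=(f_v,g_v)\ne0$ then become analytic functions on the $N$-dimensional manifold $\widetilde X=X\times\R_+^2$. We work near a generic point of $\widetilde X$, so that each of the finitely many analytic functions below is either identically zero or nowhere zero.

Let $\Omega$ be the span of all $df_v,dg_v$ in the cotangent space at this point. Neither $f$ nor $g$ vanishes at all vertices. Otherwise every $\theta_e$ would lie in $\pi\Z$, whereas $\dim X=N-2\ge1$. So the vertex values detect both scalings, and $\Omega$ and the $d\theta_e$ together span the cotangent space.

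\smallskip\noindent\textbf{Step 2: vertices and edges.}
Call $v$ \emph{null} if $f_vg_v=0$, and \emph{full} otherwise. At a full vertex put $a_{v,e}=\partial_ef(v)/f_v$. By \eqref{eq:orth}, $a_{v,e}\ne0$ and $\partial_eg(v)/g_v=-1/a_{v,e}$. The vertex conditions give
\begin{equation}\label{eq:slopes}
\sum_{e\ni v}a_{v,e}=0,\qquad\sum_{e\ni v}\frac1{a_{v,e}}=0.
\end{equation}
For three real numbers, these equations would imply $\sum a_{v,e}^2=0$. Hence full vertices have degree at least four. Null vertices have degree at least three.

An edge $e=uv$ is of one of three kinds.
\begin{enumerate}
\item[(a)] $\sin\theta_e\ne0$ and $f_ug_v+f_vg_u\ne0$. By \eqref{eq:me} and \eqref{eq:orth}, $\cos\theta_e$ is a function of $F_u,F_v$, so $d\theta_e\in\Omega$. By \eqref{eq:dtn}, also $da_{v,e}\in\Omega$ if $v$ is full, and likewise for $u$.
\item[(b)] $\sin\theta_e\ne0$ and $f_ug_v+f_vg_u=0$. Here $F_u$ and $F_v$ are linearly independent, since the end values determine a solution on $e$. So $f_ug_v=-f_vg_u\ne0$ and both ends are full. Equation \eqref{eq:me} gives $f_ug_u+f_vg_v=0$, whence $F_v=\pm(f_u,-g_u)$. Thus $f$ is even or odd about the midpoint of $e$, and $a_{u,e}=a_{v,e}$ equals $\tan(\theta_e/2)$ or $-\cot(\theta_e/2)$.
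\item[(c)] $\sin\theta_e=0$. Then $d\theta_e=0$ and $F_v=\pm F_u$. Either both ends are null, or both are full and $a_{u,e}=-a_{v,e}$.
\end{enumerate}
Call $e$ \emph{free} if it is of kind (b), or of kind (c) with full ends. For a free edge, let $a_e$ be one of its two slopes. The other is $\pm a_e$, and $d\theta_e$ is a multiple of $da_e$. For an edge that is not free, $d\theta_e$ lies in $\Omega$, and so does the differential of the slope at any full end.

\smallskip\noindent\textbf{Step 3: the count.}
A \emph{cluster} is a connected component of the graph formed by the full vertices and the free edges. Suppose that a cluster $C$ has $n_C$ vertices and $s_C$ free edges, and that $h_C$ ends of non-free edges are attached to it. Let $\rho_C$ be the dimension of the space of linear relations modulo $\Omega$ among its $s_C$ covectors $da_e$.

Within a cluster the values $f_v$ agree up to sign, and so do the values $g_v$. A cluster therefore contributes at most two to $\dim\Omega$. A null vertex contributes at most one. Since $\Omega$ and the $da_e$ span the cotangent space,
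\[
N\le\#\{\text{null vertices}\}+\sum_C(2+s_C-\rho_C).
\]
On the other hand, $N=\sum_{v\ \mathrm{null}}\frac12\deg v+\sum_C(s_C+\frac12h_C)$. Subtracting,
\begin{equation}\label{eq:count}
\sum_{v\ \mathrm{null}}\Big(\frac{\deg v}2-1\Big)+\sum_C\Big(\rho_C+\frac{h_C}2-2\Big)\le0.
\end{equation}

Differentiating \eqref{eq:slopes} gives two relations at each full vertex $v$:
\[
\sum_{e\ni v,\ e\ \mathrm{free}}da_{v,e}\in\Omega,\qquad\sum_{e\ni v,\ e\ \mathrm{free}}a_e^{-2}\,da_{v,e}\in\Omega.
\]
They have two consequences.
\begin{enumerate}
\item[(i)] $\rho_C\ge n_C-1$. To see this, take a rooted spanning tree of $C$. The first relations at the non-root vertices form an invertible triangular matrix on its edges.
\item[(ii)] If $v$ has at least three free edges, there are two independent relations involving only these edges. The two displayed relations will do, unless all the $a_e^2$ at $v$ coincide. In that case they coincide identically, and we use the relations $da_e=\pm da_{e'}$.
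\end{enumerate}

We claim that a cluster with $n_C\ge2$ contributes a positive term to \eqref{eq:count}.
\begin{itemize}
\item If $n_C\ge4$, or if $n_C=3$ and $h_C>0$, this follows from (i).
\item If $n_C=3$ and $h_C=0$, choose an edge $e=uw$ of $C$ and let $v$ be the third vertex. The two relations given by (ii) at $v$ do not involve $e$, while the first relation at $u$ does. So $\rho_C\ge3$.
\item If $n_C=2$ and $s_C\le2$, then $h_C\ge8-2s_C\ge4$ and $\rho_C\ge1$.
\item If $n_C=2$ and $s_C\ge3$, then $\rho_C\ge2$ by (ii). Also $h_C>0$, since otherwise $\Gamma$ would be a mandarin with at least four edges.
\end{itemize}
Null vertices contribute positive terms as well. A cluster with a single vertex $v$ has no free edges, and contributes $\frac12\deg v-2\ge0$.

So all terms of \eqref{eq:count} vanish. Every vertex is full and has degree four, and every edge is of kind (a). Consequently $\dim\Omega=N=2|V|$, where $V$ is the vertex set. The functions $f_v,g_v$ are therefore local coordinates on $\widetilde X$.

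\smallskip\noindent\textbf{Step 4: the remaining case.}
Let $u,v$ be adjacent. By \eqref{eq:me}, all edges joining them have the same cosine $c_{uv}$, a function of $F_u$ and $F_v$ alone. Their sines are $\sigma_es_{uv}$, with $s_{uv}=(1-c_{uv}^2)^{1/2}$ and constant signs $\sigma_e$. Let $n_{uv}$ be the sum of these signs. By \eqref{eq:dtn}, the vertex condition at $v$ reads
\[
\sum_{u\sim v}n_{uv}J_{uv}=0,\qquad J_{uv}:=\frac{F_u-c_{uv}F_v}{s_{uv}}.
\]
Vary one $F_u$ and keep the other coordinates fixed. Only the term indexed by $u$ can change. If $n_{uv}\ne0$, then $J_{uv}$ stays constant, and $F_u=c_{uv}F_v+s_{uv}J_{uv}$ is confined to a fixed curve. This is impossible, since $F_u$ ranges over an open subset of the plane.

So all $n_{uv}$ vanish. By \eqref{eq:dtn}, every choice of vertex values then extends to an element of $E(\theta)$. Hence $|V|=\dim E(\theta)=2$, and $\Gamma$ is the mandarin with four edges. This is a contradiction.
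\end{proof}

\section{Genericity theorems}
\subsection{Proof of Theorem \ref{thm:joint} -- Joint genericity}
Near a given $\ell^0$, a simple eigenvalue continues to an analytic \emph{branch} $k(\ell)$ of the same type. The branch is homogeneous of degree $-1$. We extend it holomorphically to a small ball in $\C^N$.

\begin{prop}\label{prop:dense}
Let $k_1,\dots,k_n$ be branches near $\ell^0$, with distinct values at $\ell^0$ and with an admissible list of types $(\Gamma_j,p_j)$. Put $z_j=\exp(ik_j\ell)$. Then the image of $\ell\mapsto(\ell;(k_j,z_j)_j)$ is Zariski dense in
\[
\mathcal V=\C^N\times\prod_{j=1}^n\big(\C\times Z(p_j)\big).
\]
\end{prop}

\begin{proof}
The variety $\mathcal V$ is irreducible of dimension $N+nN$. We must show that the field $\mathcal F=\C(\ell,(k_j,z_j)_j)$ of meromorphic functions has this transcendence degree. We use induction on $n$, the case $n=0$ being trivial.

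A \emph{relation} is a tuple $m=(m_1,\dots,m_n)\in(\Q^N)^n$ such that
\begin{equation}\label{eq:rel}
\sum_jk_j\langle m_j,\ell\rangle=c\quad\text{is constant}.
\end{equation}
Let $r$ be the dimension of the space of relations. The functions $y_{j,e}=ik_j\ell_e$ span a space of dimension $nN-r$ over $\Q$ modulo constants. Their Jacobian has rank at least $N-1$, because they determine the ratios $\ell_e/\ell_1$. By Theorem \ref{thm:Ax}, the $y_{j,e}$ and their exponentials generate a field of transcendence degree at least $nN-r+N-1$. The derivation $\sum\ell_e\,\partial/\partial\ell_e$ kills this field but does not kill $\ell_1$, so $\ell_1$ is transcendental over it. Thus
\begin{equation}\label{eq:ax}
\trdeg_\C\mathcal F\ge N+nN-r.
\end{equation}
It remains to prove that $r=0$. By induction, any $n-1$ of the branches are algebraically independent over $\C(\ell)$. In a non-zero relation, therefore, every $m_j$ is non-zero.

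\smallskip\noindent\textbf{The case $r=1$.}
Take a non-zero integral relation. It lowers the transcendence degree twice. First, \eqref{eq:rel} gives $\trdeg\C(\ell,(k_j)_j)\le N+n-1$. Second, exponentiating \eqref{eq:rel} shows that the character $\prod_{j,e}z_{j,e}^{m_{j,e}}$ is constant along the image.

This character is not constant on $\prod Z(p_j)$. Otherwise $Z(p_1)$ would be a coset of a subtorus of dimension $N-1\ge1$, contrary to Lemma \ref{lem:stab}. Hence $\trdeg\C((z_j)_j)\le n(N-1)-1$. Adding the two bounds gives $\trdeg\mathcal F\le N+nN-2$, which contradicts \eqref{eq:ax}.

\smallskip\noindent\textbf{The case $r\ge2$.}
Take independent relations $m,m'$, with constants $c,c'$. The vectors $m_n$ and $m_n'$ are independent, since otherwise some non-zero relation would have last component zero. Eliminating $k_n$ gives
\[
\sum_{j<n}k_j\big(\langle m_j,\ell\rangle\langle m_n',\ell\rangle-\langle m_j',\ell\rangle\langle m_n,\ell\rangle\big)=c\langle m_n',\ell\rangle-c'\langle m_n,\ell\rangle.
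\]
By induction, the right side and all the coefficients on the left vanish. So $c=c'=0$, and $\langle m_n,\ell\rangle$ divides each $\langle m_j,\ell\rangle$. Dividing \eqref{eq:rel} by $\langle m_n,\ell\rangle$ and clearing denominators, we find non-zero integers $a_j$ without a common factor such that
\[
\sum_ja_jk_j=0,\qquad\text{and hence}\qquad\prod_j[a_j]z_j=1.
\]
Since the $k_j$ are positive at $\ell^0$, we have $n\ge2$.

If $n=2$, then $ak_1=bk_2$ with $a,b$ positive and coprime. By induction, the image of each $z_j$ is Zariski dense in $Z(p_j)$, so $[a]Z(p_1)=[b]Z(p_2)$. Lemma \ref{lem:dil} gives $k_1=k_2$, a contradiction.

If $n\ge3$, put $Y_j=[a_j]Z(p_j)$. These are closed irreducible hypersurfaces in $(\C^*)^N$. By induction, $(z_1,\dots,z_{n-1})$ has dense image in $\prod_{j<n}Z(p_j)$, so $Y_1Y_2\cdots Y_{n-1}\subset Y_n^{-1}$. Fix a point in each of $Y_3,\dots,Y_{n-1}$. We see that the translates $yY_1$, for $y\in Y_2$, all equal one hypersurface. As $Y_2$ is infinite, this contradicts Lemma \ref{lem:stab}.
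\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:joint}]
We eliminate the traces as in \cite[\S6.1]{Al}. Let $A_j(z)$ be the polynomial matrix $M\adj(I-U(z))$ of the graph $\Gamma_j$. At $z\in\reg(\Gamma_j)$ it has rank one, and its columns span the line of traces over $z$. For each choice $\alpha$ of one column from every $A_j$, substitute these columns for the $x_j$ in $q$. This gives finitely many polynomials $Q_\alpha(\ell;(k_j,z_j)_j)$.

By homogeneity, $q$ vanishes at a point of \eqref{eq:product} if and only if all the $Q_\alpha$ vanish there. In particular, some $Q_\alpha$ is not identically zero on $\mathcal V$.

(1) Consider the set of tuples $(\ell,k_1,\dots,k_n)$ with distinct $k_j$ of the given types. It is covered by countably many graphs of tuples of branches over closed balls in $\R_+^N$. On each ball, Proposition \ref{prop:dense} shows that some $Q_\alpha$ restricts to a non-zero analytic function of $\ell$. So \eqref{eq:nonzero} fails there on a compact semianalytic set of positive codimension. Removing these sets and the sets $\mathcal M(\Gamma_j)$ leaves a strongly generic set.

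(2) Fix $\ell$, and choose $Q=Q_\alpha(\ell;\cdot)$ that is not identically zero on $\prod(\C\times Z(p_j))$. Write $Q=\sum_\nu k^\nu q_\nu(z)$, and discard the $q_\nu$ that vanish on $\prod Z(p_j)$. Let $R(k,z)$ be the part of highest degree $D$ in $k$. On the compact set $Y=\prod([0,1]\times(Z(p_j)\cap\T^N))$ we have
\[
T^{-D}Q(Ts,z)=R(s,z)+O(1/T).
\]
The zeros of $R$ in $Y$ lie in a complex variety of dimension at most $nN-1$, and also in the totally real manifold $\R^n\times\T^{nN}$. So they form a set of real dimension at most $nN-1$.

Apply Theorem \ref{thm:BG} with $sT$ in place of $T$, for each $s\in(0,1]$. It shows that the counting measures of the points $(k_j/T,\exp(ik_j\ell))_j$, divided by $T^n$, converge weakly to a measure $\mu$. This measure is absolutely continuous with respect to $nN$-dimensional volume on $\prod([0,1]\times\Sigma(\Gamma_j))$.

For any $\varepsilon>0$ and large $T$, the tuples violating \eqref{eq:nonzero} lie in the closed set $Y\cap\{|R|\le\varepsilon\}$. The upper limit of their number divided by $T^n$ is therefore at most $\mu(Y\cap\{|R|\le\varepsilon\})$. This tends to zero with $\varepsilon$.
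\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:indep}]
We may assume that $\pi\in K$. Apply Theorem \ref{thm:joint} to every admissible list and every non-zero $q\in K[\ell,k_1,\dots,k_n]$. There are countably many such choices, and intersecting the resulting sets gives (1) and (2). Part (3) follows from (1), since replacing $\ell_e$ by $2\pi/\ell_e$ preserves algebraic independence over $K$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing} -- The singular set}
The upper bounds are $\dim\sing(\Gamma)\le N-2$ and Proposition \ref{prop:count}. We show that they are attained.

Suppose that $e$ is a loop at $v$, and set $\theta_e=2\pi$. Then $\sin t$ on $e$ is a loop state. Any eigenfunction of $\Gamma\setminus e$ with eigenvalue $1$ extends to a second eigenfunction by $f_v\cos t$. So $\sing(\Gamma)$ contains a copy of $\Sigma(\Gamma\setminus e)$, which has dimension $N-2$.

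Suppose that $\Gamma$ is a mandarin with $N\ge4$, and put $t_e=\tan(\theta_e/2)$. There is both an even and an odd eigenfunction when $\sum t_e=\sum1/t_e=0$. These equations define a manifold of dimension $N-2$ near any solution whose $t_e^2$ are not all equal. For $N=4$ take $(1,-1,2,-2)$. For $N\ge5$ take $(1,\dots,1,a,1/a)$ with $a+1/a=2-N$.

Now let $\Gamma$ have no loops and $\lambda$ leaves. Counting degrees gives $N\le3\beta-3+2\lambda$. If $\beta+\lambda\le2$, then $\Gamma$ is the mandarin with three edges. In that case $(1,1,1)$ is a singular point, as required.

If $\beta+\lambda\ge3$, choose a spanning tree and set $\theta_e=2\pi$ on its non-pendant edges. Select three of the remaining $\beta+\lambda$ edges. On a selected edge set $\theta_e=\pi/2$ if it is pendant, and $\theta_e=\pi$ if it is not. On all other edges set $\theta_e=\pi/4$.

An element of $E(\theta)$ takes a common value at the non-leaf vertices, and the selected edges force this value to be zero. It therefore vanishes on the edges of length $\pi/4$. On a selected edge it equals $c_e\sin t$, with $t$ measured from a non-leaf end. The vertex conditions can be solved on the tree, and uniquely so, exactly when $\sum w_ec_e=0$. Here $w_e=1$ for a pendant edge and $w_e=2$ otherwise. Thus $\dim E(\theta)=2$, and the three forms $m_e=c_e^2$ are linearly independent. Lemma \ref{lem:var}(2) gives $\dim\sing(\Gamma)\ge N-3$.

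The dimension of $\mathcal M(\Gamma)$ follows from Lemma \ref{lem:cone}. Suppose that it is $N-2$ and that $\ell,\ell'\notin\mathcal M(\Gamma)$. The points $\ell''$ for which $[\ell,\ell'']$ or $[\ell',\ell'']$ meets $\mathcal M(\Gamma)$ form a set of dimension at most $N-1$. Any other $\ell''\in\R_+^N$ gives the required path. \qed

\subsection{Proof of Theorem \ref{thm:support} -- Arbitrary lengths}
We combine the cosine functions used in \cite{HKMP} for commensurable lengths with recurrence, as in \cite{PT,Ku2}. Using them as approximate eigenfunctions removes the need for a simple eigenvalue. Implied constants depend only on $(\Gamma,\ell)$. We write $k_n^2$ for the eigenvalue of $f_n$ and put $L=\sum\ell_e$.

For small $\varepsilon>0$, let $K_\varepsilon$ be the set of large $k$ such that $|k\ell_e-2\pi j_e|\le\varepsilon$ for all $e$, with some integers $j_e\ge1$. By uniform recurrence of linear flows on the torus, $K_\varepsilon$ has bounded gaps. For $k\in K_\varepsilon$ put $\kappa_e=2\pi j_e/\ell_e$, and define $\varphi=\cos(\kappa_et)$ on each edge $e$. This function satisfies the vertex conditions, and
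\[
\|\varphi\|^2=L/2,\qquad\|(\Delta-k^2)\varphi\|=O(\varepsilon k).
\]
Hence the indices with $|k_n-k|>\sqrt\varepsilon$ contribute $O(\varepsilon)$ to $\sum_n|\langle f_n,\varphi\rangle|^2$. Only $O(1)$ indices remain, by Weyl's law $\#\{n:k_n\le T\}=LT/\pi+O(1)$. So some $n$ satisfies $|k_n-k|\le\sqrt\varepsilon$ and $|\langle f_n,\varphi\rangle|\ge c$, where $c>0$ is independent of $k$ and $\varepsilon$.

Since $\|f_n\|=1$ and $k_n$ is large, the amplitudes of $f_n$ are bounded. Thus, uniformly on the edge $e$,
\[
f_n=A_e\cos(\kappa_et)+B_e\sin(\kappa_et)+O(\sqrt\varepsilon).
\]
Both end values of $f_n$ on $e$ are $A_e+O(\sqrt\varepsilon)$. As $\Gamma$ is connected, there is a number $A$ such that all vertex values and all $A_e$ equal $A+O(\sqrt\varepsilon)$. Then $\langle f_n,\varphi\rangle=AL/2+O(\sqrt\varepsilon)$.

For a fixed small $\varepsilon$, it follows that $f_n$ vanishes at no vertex. Such an eigenvalue $k_n$ lies within distance $1$ of every $k\in K_\varepsilon$. The bounded gaps of $K_\varepsilon$ and Weyl's law give positive lower density. \qed

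\section{Future work}
\subsection{Prescribed lengths}
Corollary \ref{cor:indep} does not identify a particular length vector with independent spectrum. For a given $\Q$-independent $\ell$ we prove only the density statement in Theorem \ref{thm:joint}(2). The case of algebraic lengths appears to require Schanuel's conjecture for numbers in place of Ax's theorem, as in \cite{KS}.

\subsection{Higher multiplicities}
Theorem \ref{thm:sing} concerns multiplicity at least two. We have not determined the dimension of the set of points with multiplicity at least $d$ for $d\ge3$. For trees it is described in \cite{Ch}.

\end{document}
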